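\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[centering,text={15.5cm,23cm}]{geometry}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\scrP}{\mathscr{P}}
\newcommand{\scrS}{\mathscr{S}}
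\newcommand{\scrM}{\mathscr{M}}
\newcommand{\foM}{\mathfrak{M}}
\newcommand{\foY}{\mathfrak{Y}}
\newcommand{\foc}{\mathfrak{c}}
\newcommand{\fom}{\mathfrak{m}}
\newcommand{\fop}{\mathfrak{p}}
\newcommand{\fou}{\mathfrak{u}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[The canonical wall structure of an arbitrary pair]{The canonical wall
structure of an arbitrary log Calabi-Yau pair}
\author{Claude}
\date{Autonomous unpublished manuscript}

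\begin{abstract}
Gross and Siebert attach a mirror ring to every simple normal crossings log
Calabi-Yau pair $(X,D)$. They describe this ring by a canonical wall structure
when $D$ has a zero-dimensional stratum and the pair satisfies certain
minimality and connectedness conditions. We remove these hypotheses. For every
log Calabi-Yau pair, and also for every pair with $\pm(K_X+D)$ nef, we construct
a wall structure from punctured invariants. We prove that it is consistent, and
that it is the only consistent wall structure whose broken lines compute the
intrinsic mirror. A new kind of wall is needed, at which broken lines are
reflected. It occurs already for a surface with maximal boundary.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The work of Gross and Siebert contains two descriptions of the mirror of a log
Calabi-Yau pair. The first gives the coordinate ring directly and applies to
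every pair \cite{Assoc}. The second assembles the mirror from algebraic tori
glued along walls \cite{Walls}. It is the one used in computations, and it has
been available only for a restricted class of pairs. We show here that the two
descriptions have the same scope.

\subsubsection*{The intrinsic mirror and Assumption T}
Let $X$ be non-singular of dimension $n$ and projective over a point or a curve,
and let $D=\sum D_i$ be a simple normal crossings divisor. The pair is \emph{log
Calabi-Yau} if $K_X+D\equiv\sum a_iD_i$ with rational $a_i\ge0$. The divisors
with $a_i=0$ are called good, and their dual cone complex is the skeleton $B$.
The intrinsic mirror ring $R$ has a basis $\vartheta_p$ indexed by the integral
points of $B$. Its structure constants $\alpha_{pqr}$ are three-pointed
punctured Gromov-Witten invariants. The same ring is defined when $\pm(K_X+D)$
is nef, with all divisors counted as good.

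The main theorems of \cite{Walls} recover $R$ from a wall structure under a
hypothesis called Assumption~T. It requires a good zero-dimensional stratum, it
forbids good one-dimensional strata to meet bad divisors, and it imposes
connectedness on the good boundary of the larger good strata. This excludes
smooth anticanonical divisors and non-maximal degenerations of Calabi-Yau
manifolds. The assumption is also lost on blowing up a general point of a
one-dimensional stratum, which does not change $X\setminus D$. Nor is it a
consequence of the existence of minimal models, for which a proof has recently
been announced \cite{OAI}. Example~\ref{ex:klein} is a surface of log Kodaira
dimension zero with maximal boundary, none of whose compactifications satisfies
Assumption~T.

\subsubsection*{Slabs, reflectors and screens}
In general $B$ is not a pseudomanifold, and its maximal cones may have different
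dimensions. Inside a maximal cone $\sigma$ this will make no difference. The
walls there are given by the formula of \cite{Walls}, with the puncture
constrained to a point of the stratum $X_\sigma$. At a facet $\rho$ of $\sigma$
there are three possibilities, and the number of cones properly containing
$\rho$ decides between them. Write $Z$ for the monomial transverse to $\rho$.
\begin{itemize}
\item With two such cones, broken lines cross $\rho$. The local equation of the
mirror is $YY'=f$, as for the slabs of \cite{Theta}.
\item With one, broken lines are \emph{reflected}. The mirror has a local
coordinate $Y=Z+\sum_{b\ge1}w_bZ^{-b}$, and the law of reflection is given by
the Faber polynomials of $Y$.
\item With three or more, broken lines are absorbed.
\end{itemize}
The functions $f$ and $Y$ count punctured cylinders. Wall structures of this
kind are defined in \S\ref{sec:setup}.

\subsubsection*{Statement of main results}
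In the three theorems below, $(X,D)$ is any pair as above that is log Calabi-Yau
or has $\pm(K_X+D)$ nef. We keep the convention of \cite{Walls} that
intersections of the $D_i$ are connected.

Section~\ref{sec:maps} contains the geometric input. The key tropical lemma of
\cite{Walls} depends on balancing in an affine structure on $B$, which we do not
have. We replace it by Lemma~\ref{lem:key}, which counts the zeros of a
logarithmic Jacobian along a punctured map through a general point of
$X_\sigma$. Bad divisors do no harm in this count because $\sum a_iD_i$ has
\emph{integral} slope along every edge of a tropical curve.

In \S\ref{sec:canonical} we construct the canonical wall structure $\scrS_\can$
and the generating functions $\vartheta_p^{\log}(x)$ of two-pointed punctured
invariants. The first result compares the latter with the sums $\vartheta_p(x)$
over broken lines.

\begin{thmA}
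$\scrS_\can$ is a wall structure on $B$, and
$\vartheta_p(x)=\vartheta^{\log}_p(x)$ for all $p\in B(\ZZ)$ and all general
$x\in B$.
\end{thmA}

Consistency means that these local expressions patch, as in
\cite[Thm.~5.1]{Walls}.

\begin{thmB}
$\scrS_\can$ is consistent. Moreover, the wall crossing automorphisms along any
closed chain of chambers in a maximal cone compose to the identity.
\end{thmB}

\begin{thmC}
For $p,q,r\in B(\ZZ)$ and $x$ general in a chamber containing $r$, the structure
constant $\alpha_{pqr}$ of \cite{Assoc} is the coefficient of $z^r$ in
$\vartheta_p(x)\vartheta_q(x)$. Thus the ring of theta functions of $\scrS_\can$
is the intrinsic mirror ring. Up to refinement, $\scrS_\can$ is the only
consistent wall structure with this property.
\end{thmC}

The proofs occupy \S\S\ref{sec:ring}--\ref{sec:consistency}. They also identify
the local models of the wall structure with open subschemes of $\Spec R$. In
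\S\ref{sec:examples} we recover the wall structure of \cite{Walls} under
Assumption~T. We also show that a reflector in an $n$-dimensional cone has the
form $Y=Z+wZ^{-1}$, with $w=0$ if the $a_i$ are integers. In
Example~\ref{ex:klein} we find $w\ne0$. By uniqueness, reflectors therefore
cannot be dispensed with, even for maximal boundary.

Three features of \cite{Walls} are not extended here. We use the associativity
theorem of \cite{Assoc}, so we obtain no new proof of it. For the same reason
the base in the relative case is a curve, and not the spectrum of a complete
DVR. Finally, Theorem~A is an equality of sums, as in \cite[Thm.~4.5]{Walls},
and we do not refine it type by type.

\subsubsection*{Related work}
The closest result is due to Johnston \cite{Johnston}. He defines logarithmic
theta functions for all log Calabi-Yau pairs, proves that they give ring
homomorphisms out of $R$, and so generalizes \cite[Thm.~6.1]{Walls}. The
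homomorphism property in our Theorem~\ref{thm:expansion} is thus his in the log
Calabi-Yau case. We give a direct proof because we need the more precise
Proposition~\ref{prop:asymptotic}, as well as the nef case. Walls are considered
in \cite{Johnston} only under Assumption~T. Earlier, You \cite{You2} defined
theta functions by orbifold invariants with two markings of very large contact
order, and Proposition~\ref{prop:asymptotic} is a logarithmic form of that idea.

Keel, White and Yu \cite{KWY} build a scattering diagram from non-archimedean
cylinders, assuming maximal boundary, a minimal model and a proper exhaustion.
Our use of cylinders at facets follows this idea, which goes back to \cite{KY}.
Lemma~\ref{lem:key} is a punctured analogue of the volume form argument for
skeletal curves in \cite{KY}. For a smooth divisor, theta functions and their
products were expressed by two-pointed relative invariants in
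\cite{Graefnitz,Wang,You1}; this is the case of a single reflector. The
definitions of wall types and broken line types, and the multiplicity
computations in \S\ref{sec:ring} and the appendix, are adapted from
\cite{Walls}.

\section{The basic setup}\label{sec:setup}

\subsection{Pairs and their mirror rings}
Let $\kk$ be algebraically closed of characteristic zero. Let $X$ be a
non-singular variety of dimension $n$, with the log structure of a simple normal
crossings divisor $D=\sum D_i$. All intersections of the $D_i$ are assumed
connected. We are given a projective log smooth morphism $X\to S$, where $S$ is
$\Spec\kk$ or a non-singular affine curve with the log structure of one point.
Punctured maps are always taken over $\kk$. We assume one of the following.
\begin{itemize}
\item[(CY)] $K_X+D\equiv\sum a_iD_i$ with fixed $a_i\in\QQ_{\ge0}$. If $S$ is a
curve, the $a_i$ are normalized to vanish on some component of the special
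fibre.
\item[(N)] $K_X+D$ or $-(K_X+D)$ is nef. We then put $a_i=0$ for all $i$.
\end{itemize}

Let $\Lambda=\bigoplus\ZZ e_i$ be dual to $\bigoplus\ZZ D_i$, and let $a$ be the
linear function on $\Lambda_\RR$ with $a(e_i)=a_i$. The tropicalization
$\Sigma(X)$ consists of the coordinate cones $\sigma\subset\Lambda_\RR$ for
which $X_\sigma:=\bigcap_{e_i\in\sigma}D_i$ is non-empty. We write
$X^\circ_\sigma=X_\sigma\setminus\partial X_\sigma$ for the open stratum. For
any rational cone $\omega$, we write $\Lambda_\omega$ for its lattice of tangent
vectors and $\Int\omega$ for its relative interior.

The cones of $\Sigma(X)$ on which $a$ vanishes are \emph{good}. They form a
complex $\scrP$ with support $B$, and $B(\ZZ)=B\cap\Lambda$. From now on
$\sigma$ denotes a maximal cone of $\scrP$ and $d$ its dimension. A point of
$\sigma$ is \emph{general} if it lies on no rational hyperplane of
$\Lambda_{\sigma,\RR}$.

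Fix a group $H_2(X)$ of curve classes and a monoid $Q\subset H_2(X)$ as in
\cite[Basic Setup~1.6]{Assoc}. Thus $Q$ is finitely generated and saturated, its
units are the torsion classes, and non-constant stable maps have non-invertible
classes in $Q$. Fix an ideal $I\subset Q$ with finite complement, and put
$\kk_I=\kk[Q]/I$. The monomials $t^A$ with $A$ non-invertible generate a
nilpotent ideal $\fom$, and $\kk_I/\fom$ is a product of fields. For a curve
class $A$ put
\[
\bar A=\sum(A\cdot D_i)\,e_i\in\Lambda .
\]

By \cite[Thms.~1.9, 1.15]{Assoc}, the rule
\[
\vartheta_p\vartheta_q=\sum_{r\in B(\ZZ)}\alpha_{pqr}\vartheta_r,\qquad
\alpha_{pqr}=\sum_{A\in Q\setminus I}N^A_{pqr}t^A,
\]
makes $R=\bigoplus_{p\in B(\ZZ)}\kk_I\vartheta_p$ a commutative and associative
$\kk_I$-algebra with unit $\vartheta_0$. The definition of $N^A_{pqr}$ is
recalled in \S\ref{sec:ring}. This number vanishes unless $A\cdot(K_X+D)=0$ and
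$\bar A=p+q-r$.

\subsection{Wall structures}
A finite set of rational linear hyperplanes in $\Lambda_\RR$ cuts $\scrP$ into
cells. The maximal cells are called \emph{chambers}, and the facets of chambers
are called \emph{panels}.

\begin{definition}
Let $\fop$ be a panel of a chamber $\fou\subset\sigma$. If $\fop$ meets
$\Int\sigma$, it is a \emph{wall}. Otherwise it lies in a facet $\rho$ of
$\sigma$. It is then a \emph{reflector}, a \emph{slab} or a \emph{screen},
according as $\rho$ is a proper face of one, two, or at least three cones of
$\scrP$.
\end{definition}

Put $R_\fou=\kk_I[\Lambda_\sigma]$, with monomials written $z^m$. Let
$\delta_\fou:\Lambda_\sigma\to\ZZ$ be the surjection that vanishes on $\fop$ and
is positive on $\Int\fou$. A monomial $z^m\in R_\fou$ is \emph{incoming} at
$\fop$ if $\delta_\fou(m)>0$, and \emph{outgoing} if $\delta_\fou(m)<0$. When
$\fop\subset\rho$, we write $e$ for the basis vector in $\sigma\setminus\rho$
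and $Z=z^e$, so that $R_\fou=\kk_I[\Lambda_\rho][Z^{\pm1}]$. A wall or slab lies
in exactly one other chamber $\fou'$, which also has dimension $d$. Primes will
refer to that chamber.

\begin{definition}
A \emph{wall structure} on $B$ is a subdivision as above, together with
\begin{enumerate}
\item a function $f_\fop\in1+\fom[\Lambda_\fop]$ for each wall;
\item a function $f_\fop\in\fom[\Lambda_\rho]$ for each slab;
\item a finite sum $Y_\fop=Z+\sum_{b\ge1}w_bZ^{-b}$, with
$w_b\in\fom[\Lambda_\rho]$, for each reflector.
\end{enumerate}
A \emph{refinement} adds hyperplanes, and assigns the function $1$ to the new
walls.
\end{definition}

For a reflector and $b\ge1$, the \emph{Faber polynomial} $\Phi_b$ is the unique
polynomial over $\kk_I[\Lambda_\rho]$ such that $\Phi_b(Y_\fop)-Z^b$ contains
only negative powers of $Z$.

\begin{definition}
Let $z^m\in R_\fou$ be incoming at $\fop$, and put $b=\delta_\fou(m)$. If
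$\fop\subset\rho$, write $z^m=z^\mu Z^b$. The \emph{transport} $T(z^m)$ and the
\emph{local model} $R_\fop$ are defined as follows.
\begin{enumerate}
\item For a wall, $T(z^m)=z^mf_\fop^b\in R_{\fou'}$. The ring $R_\fop\subset
R_\fou\times R_{\fou'}$ is the graph of the automorphism
$\theta_\fop:z^m\mapsto z^mf_\fop^{\delta_\fou(m)}$.
\item For a slab, $T(z^m)=z^\mu f_\fop^b\,(Z')^{-b}\in R_{\fou'}$. The ring
$R_\fop\subset R_\fou\times R_{\fou'}$ is generated over $\kk_I[\Lambda_\rho]$
by $Y=(Z,f_\fop/Z')$ and $Y'=(f_\fop/Z,Z')$. These satisfy $YY'=f_\fop$.
\item For a reflector, $T(z^m)=z^\mu(\Phi_b(Y_\fop)-Z^b)\in R_\fou$, and
$R_\fop=\kk_I[\Lambda_\rho][Y_\fop]\subset R_\fou$.
\item For a screen, $T(z^m)=0$ and $R_\fop=\kk_I[\Lambda_\rho][Z]\subset
R_\fou$. Here each chamber with facet $\fop$ is treated separately.
\end{enumerate}
\end{definition}

In each case $R_\fop$ is spanned by the monomials tangent to $\fop$ and the
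elements $z^m+T(z^m)$ with $z^m$ incoming from either side. Hence, for every
element of $R_\fop$,
\begin{equation}\label{eq:inout}
\text{outgoing part}=T(\text{incoming part}).
\end{equation}

\begin{definition}
A \emph{broken line} with asymptotic monomial $p\in B(\ZZ)$ is a continuous path
$\gamma:(-\infty,0]\to B$ of the following form. At finitely many negative times
it lies in the relative interior of a panel. Each of the remaining segments lies
in the interior of a chamber, carries a non-zero term $cz^m$ with $c\in\kk_I$,
and has velocity $-m$. The first term is $z^p$, and each later one is a term of
the transport of its predecessor.

For general $x$, let $\vartheta_p(x)$ be the sum of the last terms of all such
broken lines with $\gamma(0)=x$.
\end{definition}

The sum is finite, since every transport other than passing straight through a
wall multiplies $c$ by an element of $\fom$.

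\begin{definition}
A wall structure is \emph{consistent} if, for every $p$, the function
$\vartheta_p(x)$ depends only on the chamber of $x$, and its values on the
chambers adjacent to any panel $\fop$ form an element of $R_\fop$.
\end{definition}

We say that a statement holds \emph{for $q\gg0$ in a cone} if it holds for all
lattice points $q$ of the cone that are far enough from its relative boundary.
For the cone $\{0\}$ this means $q=0$.

\section{Punctured maps through a general point}\label{sec:maps}

\subsection{Review of notation}
We use the theory of \cite{ACGS} in the notation of \cite[\S2.1]{Walls}. A
realizable decorated type of genus zero consists of a tree with legs, cones
$\bsigma(\cdot)\in\Sigma(X)$ for its vertices, edges and legs, contact orders
$\bu(E)\in\Lambda$, and classes $\bA(v)$. The same letter $\tau$ denotes the
cone of tropical maps $h_s$, $s\in\tau$, of this type. The universal tropical
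curve has cones $\tau_v\cong\tau$ and $\tau_E\subset\tau\times\RR_{\ge0}$, which
$h$ maps to $\Sigma(X)$.

In this paper a \emph{type} is such a decorated type with the following further
properties. The total class $A$ lies in $Q\setminus I$. Each $\bA(v)$ is either
a non-invertible element of $Q$, or is zero with $v$ at least trivalent. Every
leg $L$ has $a(\bu(L))=0$. Finally, with edges and legs oriented away from $v$,
\begin{equation}\label{eq:balance}
\overline{\bA(v)}=\sum_{E\ni v}\bu(E),\qquad
\bA(v)\cdot(K_X+D)=\sum_{E\ni v}a(\bu(E)).
\end{equation}

Consider a stable punctured map of genus zero and class $A\in Q\setminus I$,
with $A\cdot(K_X+D)=0$ and with $a(\bu(L))=0$ for all legs. Its decorated type
has all these properties. Indeed, the first equation is
\cite[Prop.~2.29]{ACGS}. The second follows from it in case (CY), and in case
(N) both sides vanish.

By \eqref{eq:balance} there are only finitely many types with a given number of
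legs and given contact orders at all legs but one. Summing the second equation
over the vertices on one side of an edge gives
\begin{equation}\label{eq:integral}
a(\bu(E))\in\ZZ\quad\text{for every edge }E.
\end{equation}

Our types have a distinguished leg $L_\out$, with vertex $v_\out$, cone
$\tau_\out$, contact order $u_\tau$ and corresponding point $x_\out$. Let $E$ be
an edge at $v$ leading away from $L_\out$. The part of the tree beyond $E$, with
$E$ as its distinguished leg, is a \emph{branch} at $v$. It is a \emph{twig} if
it has no other leg. If $\tau$ has exactly two legs $L_\inc$ and $L_\out$, the
path joining them, legs included, is the \emph{spine}.

Let $\cX$ be the Artin fan of $X$. We use the following facts from
\cite[Thms.~A, B, Prop.~3.30, \S\S3.5, 5.3]{ACGS}; see also
\cite[\S\S2.1, 3.2]{Walls}.
\begin{itemize}
\item[(P1)] The stack $\foM(\cX,\tau)$ is reduced of pure dimension
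$\ell-3-\dim\tau$, where $\ell$ is the number of legs. The maps of type exactly
$\tau$ form a dense open substack. Any map in it has a type $\omega$ that
contracts to $\tau$, and then the cone $\tau$ is a face of $\omega$.
\item[(P2)] The stack $\scrM(X,\tau)$ is Deligne-Mumford and proper over $S$.
The morphism $\varepsilon$ to
$\foM^\ev(\cX,\tau)=\foM(\cX,\tau)\times_{\underline\cX}\underline X$, formed
using $x_\out$, has a perfect obstruction theory given by
$R\pi_*f^*\Theta_X(-x_\out)$. For our types it has rank zero.
\item[(P3)] Let $\beta$ record only $A$ and the contact orders of the legs. Then
$\foM(\cX,\tau)\to\foM(\cX,\beta)$ is finite onto the closure of the locus of
type $\tau$. Its degree is the number of automorphisms of the undecorated type.
The pull-back of $\scrM(X,\beta)$ is the disjoint union of the $\scrM(X,\tau)$
over all decorations of total class $A$.
\end{itemize}

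\subsection{Dominant types}

\begin{definition}
A type $\omega$ is \emph{dominant} if $\bsigma(L_\out)=\sigma$ is a maximal cone
of $\scrP$ and the following holds. There is a basic stable punctured map
$f:C^\circ/W\to X$ of type exactly $\omega$ that sends $x_\out$ to the generic
point of $X_\sigma$. Here $W$ is a log point over an algebraically closed field
$\kappa$ of finite transcendence degree over $\kk$.
\end{definition}

If $X_\sigma$ is a point, all components of $C$ mapping to it are contracted.
The first lemma shows that this remains true near $x_\out$ in general.

\begin{lemma}\label{lem:contracted}
Let $\omega$ be dominant, $s\in\omega$, and $v$ a vertex. Suppose that $h_s$
maps all vertices of the path from $v_\out$ to $v$ into $\Int\sigma$. Then
$\bA(v)=0$, all edges and legs at $v$ have cone $\sigma$, and all branches at
$v$ are dominant.
\end{lemma}

\begin{proof}
By induction along the path, we may assume that a special point of $C_v$ maps to
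the generic point of $X_\sigma$. Then $\bsigma(v)$ is a face of $\sigma$
containing $h_s(v)$, so it equals $\sigma$. Hence $f$ restricts to a dominant
morphism of $\kk$-schemes $g:C_v\to X_\sigma$. All assertions follow if $g$ is
constant over $\kappa$. Suppose that it is not.

The points $y_1,\dots,y_j$ of $g^{-1}(\partial X_\sigma)$ are special points of
$C$. Since $\sigma$ is maximal in $\scrP$, every component of $\partial
X_\sigma$ is cut out by a divisor with $a_i>0$. So $a(\bu(E))$ is positive at
the points $y_i$, and zero at the other special points of $C_v$. By
\eqref{eq:balance} and \eqref{eq:integral},
\[
\bA(v)\cdot(K_X+D)\ge j.
\]

Let $\Theta$ be the sheaf of $\kk$-derivations of $C_v$ that are logarithmic at
the $y_i$. It is an extension of $\Der_\kk(\kappa)\otimes_\kappa\cO$ by
$T_{C_v/\kappa}(-\sum y_i)$. The differential $\Theta\to
g^*T_{X_\sigma}(-\log\partial X_\sigma)$ is generically surjective, because $g$
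is dominant. It is non-zero on the vertical subbundle, because $g$ is not
constant. We can therefore choose a subspace of $\Der_\kk(\kappa)$ of dimension
$\dim X_\sigma-1$ whose preimage in $\Theta$ maps generically isomorphically.
Taking determinants and using adjunction gives $2-j\le-\bA(v)\cdot(K_X+D)$, a
contradiction.
\end{proof}

The next lemma takes the place of \cite[Lem.~2.5]{Walls}.

\begin{lemma}\label{lem:key}
Let $\omega$ be dominant, with $f$ as in the definition.
\begin{enumerate}
\item If $\omega$ has one leg, then $\dim h(\omega_\out)<d$.
\item Suppose that $\omega$ has two legs. Let $V\subset\Lambda_{\omega,\QQ}$ be
a subspace of dimension $d-1$ such that $h_*$ is injective on
$V\oplus\QQ\subset\Lambda_{\omega_\out,\QQ}$. Let $E$ be an edge or leg of the
spine. Then $\bsigma(E)$ is good, $h_*$ is injective on
$V\oplus\QQ\subset\Lambda_{\omega_E,\QQ}$, and $f$ sends the special point of
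$E$ to the generic point of $X_{\bsigma(E)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1.} \emph{A common setting.}
Suppose that (1) fails. If $u_\omega=0$, follow edges of contact order zero away
from $L_\out$. By Lemma~\ref{lem:contracted} the vertices we meet have class
zero, so they are at least trivalent. We therefore reach an edge of non-zero
contact order, and its branch is again a counterexample. So we may assume
$u_\omega\ne0$. Then there is a subspace $V$ of dimension $d-1$ with $h_*$
injective on $V\oplus\QQ$ at $L_\out$, as in (2). We treat both cases together.

\smallskip
{\bf Step 2.} \emph{The Jacobian.}
Let $\Theta_C$ and $\Theta_W$ be the logarithmic tangent sheaves over $\kk$.
Puncturing does not change $\Theta_C$, since the added sections lie in $\mathcal
M_C^\gp$ and map to zero in $\cO_C$. Let $y$ be the special point of an edge or
leg $E$. There are exact sequences
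\begin{gather*}
0\to\Theta_{C/W}\to\Theta_C\to\Theta_W\otimes_\kappa\cO_C\to0,\qquad
0\to\Lambda_\omega\otimes\kappa\to\Theta_W\to\Der_\kk(\kappa)\to0,\\
0\to\Lambda_{\omega_E}\otimes\kappa\to\Theta_C|_y\to\Der_\kk(\kappa)\to0,\\
0\to\Lambda_{\bsigma(E)}\otimes\kappa\to f^*\Theta_X|_y\to
T_{X_{\bsigma(E)}}|_{f(y)}\to0 .
\end{gather*}
The differential $df$ maps the third sequence to the fourth, and induces $h_*$
on the left-hand terms.

Since $f(x_\out)$ is the generic point of $X_\sigma$, the space
$\Der_\kk(\kappa)$ surjects onto $T_{X_\sigma}|_{f(x_\out)}$. Choose
$U'\subset\Theta_W$ mapping isomorphically onto this tangent space. Put
$U=(V\otimes\kappa)\oplus U'$, a subspace of $\Theta_W$ of dimension $n-1$. Its
preimage $\mathcal E\subset\Theta_C$ is a vector bundle of rank $n$ with
determinant $\Theta_{C/W}$. Define
\[
J=\det(df|_{\mathcal E})\in\Gamma(C,\mathcal L),\qquad
\mathcal L=\Theta_{C/W}^{-1}\otimes f^*\cO_X(-K_X-D).
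\]
At $x_\out$, the map $df|_{\mathcal E}$ is an isomorphism on the subspace and on
the quotient. Hence $J(x_\out)\ne0$.

Suppose that $J(y)\ne0$ at the special point $y$ of some $E$. Then $h_*$ is
injective on $V\oplus\QQ\subset\mathcal E|_y$. Also $\Der_\kk(\kappa)$ surjects
onto the tangent space of $X_{\bsigma(E)}$, so $f(y)$ is its generic point. It
therefore remains to show that there is a second leg, that the spine is good,
and that $J$ vanishes at none of its special points.

\smallskip
{\bf Step 3.} \emph{Counting zeros.}
Consider the largest subtree containing $v_\out$ whose vertices have good cones
and whose edges are nodes with $J\ne0$. Let $C'$ be the corresponding subcurve.
Then $J$ is not identically zero on any component of $C'$. Let $\ell$ be the
number of legs on $C'$, and let $E_1,\dots,E_j$ be the edges leaving it. By
\eqref{eq:balance},
\[
\deg\mathcal L|_{C'}=\ell-2+\sum_{i=1}^j\bigl(1-a(\bu(E_i))\bigr).
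\]
If the far end of $E_i$ is not good, then $a(\bu(E_i))>0$, and the $i$-th
summand is at most zero by \eqref{eq:integral}. If the far end is good, the
summand is $1$, and $J$ vanishes at the node by maximality of $C'$.

It follows that $J|_{C'}$ has at most $\ell-2$ zeros other than these nodes. So
$\ell\ge2$, which proves (1). In case (2) we get $\ell=2$. Then the spine lies
in $C'$, and $J$ does not vanish at the point of $L_\inc$. The function $a\circ
h$ vanishes at the vertices of the spine and has slope zero on its legs. Hence
all cones of the spine are good.
\end{proof}

\subsection{The subdivision}\label{subsec:subdivision}
We now fix a finite set of rational hyperplanes such that each of the following
cones is an intersection of half-spaces bounded by them:
\begin{enumerate}
\item[(i)] $h(\tau_\out)$, for types with one leg;
\item[(ii)] $h(\tau_{v_\out})$, for types with two legs, both attached to
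$v_\out$;
\item[(iii)] $h(\tau_\out)$, for types with two legs and $\bu(L_\inc)$ one of
the $e_i$.
\end{enumerate}
There are finitely many such cones. In (ii) this holds because neither the
contact orders of the edges nor the cone depends on the legs.

\begin{corollary}\label{cor:notwig}
In the situation of Lemma~\ref{lem:contracted}, suppose that $h_s(v)$ lies in
the interior of a chamber. Then there is no twig at $v$. In particular, if
$\omega$ is dominant with two legs, then $h(\omega_{v_\out})$ meets the interior
of no chamber.
\end{corollary}

\begin{proof}
A twig $\omega'$ at $v$ is dominant, and $h_s(v)\in h(\omega'_\out)$. By (i) and
Lemma~\ref{lem:key}(1), this cone is a union of cells of $\sigma$ of dimension
less than $d$. This proves the first assertion. In the second, $v_\out$ would
have class zero. It would then be at least trivalent and carry a twig.
\end{proof}

\section{The canonical wall structure and logarithmic theta functions}
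\label{sec:canonical}

\subsection{The invariants}
Let $\tau$ be a type with $\ell$ legs, $\bsigma(L_\out)=\sigma$ and
$\dim\tau=d+\ell-3$. Then $\scrM(X,\tau)$ has virtual dimension $n-d=\dim
X_\sigma$. Using evaluation at $x_\out$, define rational numbers by
\[
\ev_*[\scrM(X,\tau)]^{\mathrm{virt}}=\widetilde N_\tau\,[X_\sigma],\qquad
N_\tau=\widetilde N_\tau/|\Aut(\tau)|.
\]
If $N_\tau\ne0$, then $\ev$ is dominant, so \emph{$\tau$ is a face of a dominant
type}.

For a closed point $\zeta\in X_\sigma^\circ$, let $\foM(\tau)_\zeta$ be the
fibre of $\foM^\ev(\cX,\tau)\to X_\sigma$. This morphism is flat over
$X^\circ_\sigma$. The fibre is a torsor under $\Lambda_\sigma\otimes\GG_m$ over
an open substack of $\foM(\cX,\tau)$. Hence it is reduced of dimension zero, and
\[
\widetilde N_\tau=\deg\varepsilon^![\foM(\tau)_\zeta].
\]

\begin{definition}
Let $\tau$ be as above, and suppose that $h_*$ is injective on
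$\Lambda_{\tau_\out}$. We call $\tau$ a \emph{wall type} if $\ell=1$. We call it
a \emph{broken line type for $p\in B(\ZZ)$} if $\ell=2$ and $\bu(L_\inc)=p$. In
both cases put
\[
k_\tau=|\coker(h_*:\Lambda_{\tau_\out}\to\Lambda_\sigma)_\tors|,\qquad
M_\tau=k_\tau N_\tau\,t^Az^{-u_\tau}\in\fom[\Lambda_\sigma].
\]
\end{definition}

The cone $h(\tau_\out)$ has dimension $d-1$ for a wall type and $d$ for a broken
line type. In the second case $-u_\tau=p-\bar A$. All sums over types below run
over isomorphism classes.

\begin{definition}
For $p\in B(\ZZ)$ and general $x\in\sigma$, put
\[
\vartheta_p^{\log}(x)=z^p_\sigma+\sum_{x\in h(\tau_\out)}M_\tau .
\]
The sum is over broken line types for $p$. Here $z^p_\sigma=z^p$ if
$p\in\sigma$, and $z^p_\sigma=0$ otherwise.
\end{definition}

\subsection{The construction}
Let $\fop$ be a panel of $\fou\subset\sigma$, and let $q\in B(\ZZ)$. A
\emph{cylinder type} for $(\fop,\fou,q)$ is a broken line type for $q$ with both
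legs attached to $v_\out$, and with
\[
\fop\subset h(\tau_{v_\out}),\qquad\bsigma(L_\out)=\sigma,\qquad
\delta_\fou(u_\tau)>0.
\]
Let $C_{\fop,\fou}(q)=\sum M_\tau$ be the sum over these types.

\begin{construction}\label{const:can}
The \emph{canonical wall structure} $\scrS_\can$ has the subdivision of
\S\ref{subsec:subdivision} and the following functions:
\[
\boxed{\begin{aligned}
f_\fop&=\exp\Bigl(\sum\nolimits_{\tau\text{ wall type},\ \fop\subset
h(\tau_\out)}M_\tau\Bigr)&&\text{for a wall},\\
f_\fop&=z^{e-\nu}\,C_{\fop,\fou}(\nu+e')&&\text{for a slab},\\
Y_\fop&=Z+z^{-\nu}\,C_{\fop,\fou}(\nu+e)&&\text{for a reflector}.
\end{aligned}}
\]
Here $\nu\gg0$ in $\fop$. Theorem~\ref{thm:patching} will show that the result
does not depend on $\nu$. It will also show that the function of a slab lies in
$\fom[\Lambda_\rho]$ and is symmetric in $\fou$ and $\fou'$.
\end{construction}

\section{Laurent expansions of the intrinsic mirror ring}\label{sec:ring}

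We recall the definition of $N^A_{pqr}$ from \cite[\S3]{Assoc}, in the case
$r\in\Int\sigma$. Let $\beta$ consist of the class $A$ and three legs
$L_p,L_q,L_\out$ with contact orders $p,q,-r$. For a closed point $\zeta\in
X_\sigma^\circ$, one forms the fine and saturated fibre product
\[
\foM^\ev(\cX,\beta,\zeta)=\foM^\ev(\cX,\beta)\times_{[X_\sigma/\GG_m]}
B\GG_m^\dagger .
\]
The morphism from the first factor lifts evaluation at $x_\out$, and its
tropicalization is $s\mapsto h_s(v_\out)$. The second factor is a quotient of
the standard log point. It maps to $\zeta$, with tropicalization $1\mapsto r$.
The fibre product is log smooth over $B\GG_m^\dagger$ and has pure dimension
zero. The number $N^A_{pqr}$ is the degree of the virtual pull-back of its
fundamental class, and is independent of $\zeta$.

The next result says that multiplying by $\vartheta_q$, for $q$ far out in the
direction of $x$, reads off $\vartheta_p^{\log}(x)$.

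\begin{proposition}\label{prop:asymptotic}
Let $p\in B(\ZZ)$, let $x\in\sigma$ be general, and write
$\vartheta^{\log}_p(x)=\sum c_mz^m$. There is an open convex cone
$\foc\subset\sigma$ containing $x$ such that
\[
\vartheta_p\vartheta_q=\sum c_m\vartheta_{q+m}\qquad\text{for $q\gg0$ in }\foc.
\]
\end{proposition}

\begin{proof}
Consider the finitely many cones $h(\tau_\out)$ of types with two legs,
$\bu(L_\inc)=p$ and $\bsigma(L_\out)=\sigma$. Choose $\foc$ inside a chamber,
and so small that each of these cones contains it or is disjoint from it. Take
$q$ so far inside $\foc$ that, for all $A'\in Q\setminus I$, the vectors
$q-\bar A'$ and $p+q-\bar A'$ have coordinate projection to $\Lambda_\sigma$
lying in $\foc$.

Fix $A$ and $r=p+q-\bar A\in B(\ZZ)$ with $A\cdot(K_X+D)=0$. Since $\sigma$ is
maximal, $r\in\foc$. We must show that $N^A_{pqr}$ is the coefficient of
$t^Az^{r-q}$ in $\vartheta_p^{\log}(x)$. Only finitely many types occur in
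$\scrM(X,\beta)$, each on a constructible subset. So we can choose $\zeta$ such
that every map with $f(x_\out)=\zeta$ has a dominant type.

\smallskip
{\bf Step 1.} \emph{The shape of the curves.}
Let $\omega$ be the type of such a map, and suppose that $h_s(v_\out)=r$ for
some $s\in\omega$. We claim that $h_s$ maps all vertices on the path from
$v_\out$ to $L_q$ into $\foc$. Suppose that this holds up to a vertex $v$. By
Lemma~\ref{lem:contracted}, the next edge has contact order in $\Lambda_\sigma$.
By \eqref{eq:balance} this contact order is $q-\bar A'$ or $p+q-\bar A'$, where
$A'$ is the class beyond the edge. So it lies in $\foc$, and the claim follows.

By Lemma~\ref{lem:contracted} and Corollary~\ref{cor:notwig}, each vertex of the
path has class zero and no twig. Each is at least trivalent, and only the leg
$L_p$ remains. So the path consists of $v_\out$ alone, and $v_\out$ is
trivalent.

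If $L_p$ is attached to $v_\out$, then $A=0$ and $p\in\sigma$. Otherwise
$v_\out$ has one branch, which is dominant with two legs. By
Corollary~\ref{cor:notwig} applied to this branch, the edge leading to it has
positive length at $s$.

\smallskip
{\bf Step 2.} \emph{The irreducible components.}
Let $\tau$ be the undecorated type at the generic point of a component of
$\foM^\ev(\cX,\beta,\zeta)$. By log smoothness, the cone
$\tau\times_\sigma\RR_{\ge0}$ at this point is a ray. That is, exactly one
$s\in\tau$ has $h_s(v_\out)=r$, and this $s$ is interior. So evaluation at
$v_\out$ is injective on $\Lambda_\tau$.

Only components meeting the image of $\scrM(X,\beta)$, pulled back to the fibre
product, can contribute. For these, $\tau$ is a face of a type $\omega$ as in
Step~1. There are two cases. Either $\tau$ has a single vertex, and then
$\tau\cong\sigma$. Or $v_\out$ has one branch $\tau'$, and then
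$\tau\cong\tau'_\out$ as cones with integral structure. In the second case
$h(\tau'_\out)$ contains $r$, hence $\foc$. So $\dim\tau=d$, and $\tau'$
underlies a broken line type with $x\in h(\tau'_\out)$. Conversely, every such
broken line type of class $A$ gives a type $\tau$ of this form.

\smallskip
{\bf Step 3.} \emph{The multiplicities.}
Fix $\tau$ of one of these two forms, and view $\Lambda_\tau$ as a sublattice of
$\Lambda_\sigma$. Consider a geometric generic point of the locus of type $\tau$
over $\zeta$ in $\foM^\ev(\cX,\beta)$. By Lemma~\ref{lem:logpoints}, there are
$[\Lambda_\sigma:\Lambda_\tau+\ZZ r]$ points of $\foM^\ev(\cX,\beta,\zeta)$
above it. By dimension they are generic points of components. By log smoothness,
each has multiplicity equal to the least $j>0$ with $jr\in\Lambda_\tau$, which
is $[\Lambda_\tau+\ZZ r:\Lambda_\tau]$. Hence the fundamental class pushes
forward with coefficient $[\Lambda_\sigma:\Lambda_\tau]$ along this locus.

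By (P3) and push-forward for virtual pull-backs \cite[Thm.~4.1]{Man},
\[
N^A_{pqr}=\sum_\tau[\Lambda_\sigma:\Lambda_\tau]\,N_\tau .
\]
The sum is over decorated types of the two forms above, and Step~1 shows that
only decorations with $\bA(v_\out)=0$ occur. The type with one vertex
contributes $1$, by \eqref{eq:constant}. A type with branch $\tau'$ contributes
$k_{\tau'}N_{\tau'}$, by Proposition~\ref{prop:gluing}(1).
\end{proof}

For general $x\in\sigma$, let $\iota_x:R\to\kk_I[\Lambda_\sigma]$ be the
$\kk_I$-linear map with $\iota_x(\vartheta_p)=\vartheta_p^{\log}(x)$. For
$\rho\in\scrP$, let $R[\rho^{-1}]$ be the localization of $R$ at all
$\vartheta_p$ with $p\in\rho$.

\begin{theorem}\label{thm:expansion}
\leavevmode
\begin{enumerate}
\item $\iota_x$ is a ring homomorphism. It depends only on the chamber $\fou$ of
$x$, and we write $\iota_\fou$ for it.
\item $\iota_\fou$ induces an isomorphism $R[\sigma^{-1}]\to R_\fou$.
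\item Let $\phi\in R$ and let $r\in\fou$ be a lattice point. The coefficient of
$\vartheta_r$ in $\phi$ equals the coefficient of $z^r$ in $\iota_\fou(\phi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\phi,\psi\in R$, and take $q\gg0$ in a small cone around $x$. By
Proposition~\ref{prop:asymptotic}, the coefficient of $\vartheta_{q+m}$ in
$(\phi\psi)\vartheta_q$ is that of $z^m$ in $\iota_x(\phi\psi)$. In
$\phi(\psi\vartheta_q)$ it is that of $z^m$ in $\iota_x(\phi)\iota_x(\psi)$. By
associativity the two agree. Likewise $\iota_x(\vartheta_0)=1$.

Modulo $\fom$ we have $\iota_x(\vartheta_p)=z^p_\sigma$. So the maps $\iota_x$
together identify $R/\fom R$ with the Stanley-Reisner ring of $\scrP$. As $\fom$
is nilpotent, $R$ is generated by the $\vartheta_{e_i}$ with $e_i\in B$. By
(iii) in \S\ref{subsec:subdivision}, their images depend only on the chamber.
This proves (1). The map in (2) is an isomorphism modulo $\fom$ and has flat
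target, so it is an isomorphism.

For (3), we must show that no broken line type with $x\in h(\tau_\out)$ has
$u_\tau=-r$. For fixed $p$ there are finitely many types, so we may take $x$ so
close to $r$ that $x\in h(\tau_\out)$ implies $r\in h(\tau_\out)$. If
$u_\tau=-r$, then $r=h_s(v_\out)-\lambda r$ for some $s\in\tau$ and
$\lambda\ge0$. Thus $(s,1+\lambda)$ lies in the kernel of $h_*$, contrary to the
definition of a broken line type.
\end{proof}

\section{Consistency and the correspondence theorem}\label{sec:consistency}

\subsection{Theta functions far out along a panel}
Fix a panel $\fop$ and a vector $m_0\in\Lambda$, and put $q=\nu+m_0$. Since
$Q\setminus I$ is finite, the following holds for $\nu\gg0$ in $\fop$. Let
$\fou$ be any chamber with facet $\fop$, and let $m=q-\bar A$ with $A\in
Q\setminus I$ be tangent to $\fou$. Then
\begin{equation}\label{eq:deep}
\delta_\fou(m)\ge0\ \Longrightarrow\ m\in\fou,\qquad
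\delta_\fou(m)>0\ \Longrightarrow\ m\in\Int\fou .
\end{equation}

\begin{lemma}\label{lem:onebend}
Let $\fop$ be a panel of $\fou\subset\sigma$ that is not a screen. For $\nu\gg0$
in $\fop$ and $q=\nu+m_0\in B$,
\[
\iota_\fou(\vartheta_q)=z^q_\sigma+C_{\fop,\fou}(q),\qquad
\iota_\fou(\vartheta_\nu)=z^\nu .
\]
\end{lemma}

\begin{proof}
Having fixed $\nu$, choose a general $x\in\fou$ very close to a point of
$\Int\fop$. Then every cylinder type for $(\fop,\fou,q)$ has $x\in
h(\tau_\out)$. Conversely, let $\tau$ be a broken line type for $q$ with
$N_\tau\ne0$ and $x\in h(\tau_\out)$. We show that it is a cylinder type.

Let $\omega$ be a dominant type with face $\tau$, and put $m=-u_\tau=q-\bar A$.
There is $s\in\Int\tau$ such that $y=h_s(v_\out)$ lies on the ray
$x+\RR_{>0}m$. By Corollary~\ref{cor:notwig}, $h(\tau_{v_\out})$ meets the
interior of no chamber. So \eqref{eq:deep} forces $\delta_\fou(m)<0$. The ray
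then meets $\Int\fop$. After that it either leaves $\sigma$ or stays in
$\Int\fou'$. Hence $y\in\Int\fop$. The cone $h(\tau_{v_\out})$ has dimension
$d-1$ and contains $y$ in its relative interior. As it avoids the interiors of
chambers, it has the same span as $\fop$.

Let $E$ be the edge or leg of the spine of $\tau$ at $v_\out$ other than
$L_\out$. Apply Lemma~\ref{lem:key}(2) to $\omega$ with
$V=\Lambda_{\tau,\QQ}$. It shows that $\bu(E)$ is not tangent to $\fop$. It also
shows that the cone of $E$ in $\omega$ is good of dimension at least $d$. This
cone contains $y$, and $\fop$ is not a screen, so it is maximal of dimension
$d$. Therefore $\bu(E)$ points from $y$ into a chamber with facet $\fop$. By
\eqref{eq:balance} and \eqref{eq:deep}, it lies in the interior of that chamber.

Suppose that $E$ is an edge. Then $h_s$ maps its far end into the interior of
the same chamber. But by Lemma~\ref{lem:key}(2), the branch of $\omega$ beyond
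$E$ is dominant with two legs. This contradicts Corollary~\ref{cor:notwig}. So
$E=L_\inc$, and $\tau$ is a cylinder type by (ii) in
\S\ref{subsec:subdivision}. We have also shown that $q=\bu(E)$ is not tangent to
$\fop$. Hence no type contributes when $q=\nu$.
\end{proof}

\subsection{Patching}

\begin{theorem}\label{thm:patching}
Construction~\ref{const:can} defines a wall structure, independently of $\nu$.
For every $\phi\in R$ and every panel $\fop$, the expansions of $\phi$ in the
adjacent chambers form an element of $R_\fop$. If $\fop\subset\rho$ is a slab or
a reflector, they induce an isomorphism $R[\rho^{-1}]\cong R_\fop$.
\end{theorem}

\begin{proof}
Let $\fop$ be a panel of $\fou\subset\sigma$, and take $\nu\gg0$ in $\fop$
throughout.

\smallskip
{\bf Step 1.} \emph{Walls.}
Let $q=\nu+m_0$ with $m_0\in\Lambda_\sigma$ and $\delta_\fou(m_0)=1$. Let $\tau$
be a cylinder type for $(\fop,\fou,q)$ or $(\fop,\fou',q)$ with $N_\tau\ne0$,
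and let $\omega$ be a dominant type with face $\tau$.
Lemma~\ref{lem:contracted} applies to all vertices of $\omega$ that contract to
the vertex $v_\out$ of $\tau$. So this vertex has class zero, and its twigs
$\tau_1,\dots,\tau_l$ are faces of dominant types with one leg.

The cones $h(\tau_{j,\out})$ contain $\fop$. By Lemma~\ref{lem:key}(1), they
have the same span as $\fop$. The cone $\tau$ is the fibre product of the
$\tau_{j,\out}$ over this span, and it meets their interiors. Hence
\[
d-1=\dim\tau=d-1+\sum_j\bigl(\dim\tau_{j,\out}-(d-1)\bigr).
\]
Each summand is non-negative, so all vanish, and each $\tau_j$ is a wall type.
Conversely, take any non-empty family of wall types with $\fop\subset
h(\tau_{j,\out})$ and total class outside $I$. It glues to a cylinder type.

For these types $u_\tau=\sum u_{\tau_j}-q$, which points into $\fou'$. If
pairwise non-isomorphic wall types $\tau_j$ occur $\mu_j$ times, then
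$|\Aut(\tau)|=\prod\mu_j!\,|\Aut(\tau_j)|^{\mu_j}$. So
Proposition~\ref{prop:gluing}(2) gives $M_\tau=z^q\prod
M_{\tau_j}^{\mu_j}/\mu_j!$. Summing and using Lemma~\ref{lem:onebend}, we get
\begin{equation}\label{eq:wall}
\iota_\fou(\vartheta_q)=z^q,\qquad\iota_{\fou'}(\vartheta_q)=z^qf_\fop .
\end{equation}
By Theorem~\ref{thm:expansion}(2), $\iota_{\fou'}\circ\iota_\fou^{-1}$ is an
automorphism of $\kk_I[\Lambda_\sigma]$. The vectors $q$ in \eqref{eq:wall}
generate $\Lambda_\sigma$. Hence
\begin{equation}\label{eq:theta}
\iota_{\fou'}\circ\iota_\fou^{-1}=\theta_\fop .
\end{equation}

\smallskip
{\bf Step 2.} \emph{There is no reflection at a slab or a screen.}
From now on $\fop\subset\rho$ and $q=\nu+e$. By \eqref{eq:deep} and
Theorem~\ref{thm:expansion}(3),
\begin{equation}\label{eq:shape}
\iota_\fou(\vartheta_q)=z^\nu\Bigl(Z+\sum_{b\ge1}w_bZ^{-b}\Bigr),\qquad
w_b\in\fom[\Lambda_\rho].
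\end{equation}
Let $\fou'\supset\fop$ be a chamber in another maximal cone. If $\dim\fou'=d$,
the same argument shows that $\iota_{\fou'}(\vartheta_q)$ contains only negative
powers of $Z'$. If $\dim\fou'>d$, then $\iota_{\fou'}(\vartheta_q)=0$. Indeed,
by Lemma~\ref{lem:key}(2) applied to $L_\inc$, a contributing type would give a
good cone of dimension greater than $d$ containing $q$. This is impossible since
$q\in\Int\sigma$.

Say that $\phi\in R$ \emph{avoids} $\fop$ if it involves no $\vartheta_r$ with
$r\in\fop$. By Theorem~\ref{thm:expansion}(3), this can be tested in any chamber
containing $\fop$. We apply the test only to products whose exponents lie within
bounded distance of a positive multiple of $\nu$. Such a product avoids $\fop$
exactly when its expansion in a $d$-dimensional chamber has no term tangent to
$\rho$.

Suppose that $\fop$ is a slab or a screen, so that some $\fou'$ as above exists.
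Testing in $\fou'$ shows that all positive powers of $\vartheta_q$ avoid $\fop$.
If $b$ is the least index with $w_b\ne0$, then the part of
$\iota_\fou(\vartheta_q^{b+1})$ tangent to $\rho$ is $(b+1)z^{(b+1)\nu}w_b\ne0$.
This is a contradiction. Hence
\begin{equation}\label{eq:noreflection}
\iota_\fou(\vartheta_q)=z^\nu Z .
\end{equation}

\smallskip
{\bf Step 3.} \emph{Screens.}
We claim that $\iota_{\fou'}(\vartheta_q)=0$ for some chamber
$\fou'\supset\fop$. This was shown in Step~2 if one of these chambers has
dimension greater than $d$. Otherwise there are two further $d$-dimensional
chambers $\fou'$ and $\fou''$. Put $q'=\nu+e'$. For $b\ge1$, the expansion of
$\vartheta_q\vartheta_{q'}^b$ in $\fou''$ has only negative powers of $Z''$. So
this product avoids $\fop$. By \eqref{eq:noreflection} for $\fou'$, its
expansion in $\fou'$ is $z^{b\nu}(Z')^b\iota_{\fou'}(\vartheta_q)$. Thus
$(Z')^{-b}$ does not occur in $\iota_{\fou'}(\vartheta_q)$, and the claim
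follows.

Now fix $\phi\in R$ and $b\ge1$. By the claim, $\phi\vartheta_q^b$ avoids
$\fop$. Its expansion in $\fou$ is $z^{b\nu}Z^b\iota_\fou(\phi)$. Taking
$\nu\gg0$, depending on $\phi$, shows that $Z^{-b}$ does not occur in
$\iota_\fou(\phi)$. Hence $\iota_\fou(\phi)\in R_\fop$.

\smallskip
{\bf Step 4.} \emph{Reflectors and slabs.}
Let $\iota$ be the map from $R[\rho^{-1}]$ to $R_\fou$, respectively to
$R_\fou\times R_{\fou'}$. Modulo $\fom$, the source is the polynomial ring in
$Z$ over $(\kk_I/\fom)[\Lambda_\rho]$, respectively the ring with generators
$Z,Z'$ and relation $ZZ'=0$. So $\iota$ is injective modulo $\fom$. Source and
target are flat over $\kk_I$, so $\iota$ is injective. We identify
$R[\rho^{-1}]$ with its image.

By Lemma~\ref{lem:onebend}, $\iota(\vartheta_\nu)=z^\nu$ in each factor. These
$\nu$ generate $\Lambda_\rho$, so $R[\rho^{-1}]$ contains $\kk_I[\Lambda_\rho]$.
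Put $Y=z^{-\nu}\vartheta_{\nu+e}$ and, for a slab,
$Y'=z^{-\nu}\vartheta_{\nu+e'}$. The powers of $Y$ and of $Y'$ span
$R[\rho^{-1}]$ over $\kk_I[\Lambda_\rho]$, since they do so modulo $\fom$. By
Step~2, $Y^b$ has leading term $Z^b$ and no positive power of $Z'$, and
symmetrically for $Y'$. Comparing leading terms gives:
\begin{equation}\label{eq:liouville}
\text{an element of $R[\rho^{-1}]$ with no incoming term lies in
$\kk_I[\Lambda_\rho]$.}
\end{equation}
Two choices of $\nu$ give elements $Y$ whose difference has only outgoing terms.
By \eqref{eq:liouville} this difference is zero. The same holds for $Y'$.

For a reflector, $Y=Y_\fop$ by Lemma~\ref{lem:onebend}, and so
$R[\rho^{-1}]=R_\fop$.

For a slab, \eqref{eq:noreflection} gives $Y=(Z,F')$ and $Y'=(F,Z')$, where $F$
and $F'$ have only outgoing terms. Then $YY'=(ZF,Z'F')$ has no incoming term. So
it equals some $f\in\fom[\Lambda_\rho]$, and $F=f/Z$, $F'=f/Z'$. By
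Lemma~\ref{lem:onebend}, $F=z^{-\nu}C_{\fop,\fou}(\nu+e')$. Hence $f=f_\fop$,
this function is symmetric in the two chambers, and $R[\rho^{-1}]=R_\fop$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem A]
Fix $p$. For general $x\in\fou\subset\sigma$ and $m\in\Lambda_\sigma$, let
$c(x,m)$ and $c^{\log}(x,m)$ be the coefficients of $z^m$ in $\vartheta_p(x)$
and in $\vartheta_p^{\log}(x)$. We show that they obey the same recursion.

Suppose that $m\in\fou$. The ray $x+\RR_{\ge0}m$ stays in $\Int\fou$, so a
broken line with last exponent $m$ has only one segment. Thus $c(x,m)$ is $1$ if
$m=p$, and $0$ otherwise. The same holds for $c^{\log}$ by
Theorem~\ref{thm:expansion}(3).

Suppose that $m\notin\fou$. The ray leaves $\fou$ at a point $y$ of a panel
$\fop$, and $z^m$ is outgoing at $\fop$. Since $x$ is general, $y$ lies on no
rational hyperplane in the span of $\fop$. For each incoming monomial $z^{m'}$,
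choose a general point $x'=y+\epsilon m'$ with $\epsilon>0$ small. Let
$T_{m',m}$ be the coefficient of $z^m\in R_\fou$ in $T(z^{m'})$. Deleting the
last segment of a broken line gives
\[
c(x,m)=\sum_{m'}T_{m',m}\,c(x',m').
\]
The same equation holds for $c^{\log}$, by Theorem~\ref{thm:patching} and
\eqref{eq:inout}.

All $T_{m',m}$ lie in $\fom$, except when $\fop$ is a wall and $m'=m$. In that
case the ray from $x'$ meets fewer panels of $\sigma$ than the ray from $x$.
Hence $c\equiv c^{\log}$ modulo $\fom^j$, by induction on $j$ and, for fixed
$j$, on this number of panels. Since $\fom$ is nilpotent, $c=c^{\log}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem~A, $\vartheta_p(x)=\iota_\fou(\vartheta_p)$. So consistency follows
from Theorem~\ref{thm:patching}. The assertion about closed chains follows from
\eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Theorem C]
We have $\vartheta_p(x)\vartheta_q(x)=\iota_\fou(\vartheta_p\vartheta_q)$. So
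the formula for $\alpha_{pqr}$ is Theorem~\ref{thm:expansion}(3).

Let $\scrS$ be another consistent wall structure for which the formula holds,
with theta functions $\vartheta_p^{\scrS}(x)$. After refining, we may assume
that it has the same subdivision as $\scrS_\can$. Along a broken line for
$\scrS$, the exponent changes in $\Lambda$ by an amount bounded independently of
the asymptotic monomial. At walls and slabs this follows from nilpotence of
$\fom$. At a reflector, $Z-Y_\fop$ is a Laurent polynomial in $Y_\fop$ with
nilpotent coefficients. So for large $b$, $Z^b$ is a polynomial in $Y_\fop$, and
$T(Z^b)=0$.

For $q\gg0$ in $\fou$, the last exponent of a broken line for $q$ ending at
$x\in\fou$ therefore lies in $\fou$. Hence $\vartheta_q^{\scrS}(x)=z^q$. The
product formula now says that the coefficient of $z^m$ in
$\vartheta_p^{\scrS}(x)$ is $\alpha_{p,q,q+m}$ for $q\gg0$. The same holds for
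$\scrS_\can$, so $\vartheta_p^{\scrS}(x)=\iota_\fou(\vartheta_p)$.

Finally, consider the elements $\vartheta_q$ of \eqref{eq:wall} and
\eqref{eq:shape}. Their incoming part is $z^q$, with $\delta_\fou(q)=1$. By
consistency and \eqref{eq:inout}, $T(z^q)$ is the same for both wall structures.
This transport determines $f_\fop$ or $Y_\fop$.
\end{proof}

\section{Maximal boundary and examples}\label{sec:examples}

\begin{remark}
Under Assumption~T, the canonical wall structure of \cite{Walls} is a wall
structure in our sense. Its walls in the interiors of maximal cones are kept. A
slab in $\rho$ with function $f$ is given the function
\[
f_\fop=t^{[X_\rho]}\,z^{-\sum_{e_i\in\rho}(D_i\cdot X_\rho)e_i}\,f,
\]
which absorbs the kink and the affine chart. The panels in $\partial B$ are
reflectors with $Y_\fop=Z$. The broken lines are unchanged by this translation.
By \cite[Thms.~5.1, 6.1]{Walls} and the uniqueness in Theorem~C, the result is
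$\scrS_\can$.
\end{remark}

In a cone of dimension $n$, reflection takes a simple form.

\begin{proposition}\label{prop:maximal}
Let $\fop\subset\rho$ be a reflector in a cone $\sigma$ of dimension $n$. Then
$Y_\fop=Z+wZ^{-1}$ for some $w\in\fom[\Lambda_\rho]$. If the $a_i$ are integers,
or if $X_\rho\not\cong\PP^1$, then $w=0$.
\end{proposition}

\begin{proof}
Let $\delta$ be the $e$-coordinate on $\Lambda$. Let $\tau$ be a cylinder type
for $(\fop,\fou,\nu+e)$ with $N_\tau\ne0$, and let $\omega$ be a dominant type
with face $\tau$. For the first assertion we must show that $\delta(u_\tau)=1$.

All cones of the spine of $\omega$ contain $\rho$. By Lemma~\ref{lem:key}(2),
its edges and legs have cone $\sigma$. An edge $E$ leaving the spine has
$\delta(\bu(E))=0$. Otherwise its cone would be $\sigma$, and its twig would
sweep out an $n$-dimensional cone. As $X_\sigma$ is a point, the twig would be
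dominant, contrary to Lemma~\ref{lem:key}(1). Hence the slope of $\delta\circ h$
along the spine changes only at vertices with cone $\rho$. There is at least one
such vertex $v$, because $\delta$ is positive on both legs.

For such $v$, the map $g:C_v\to X_\rho$ is non-constant, so $X_\rho\cong\PP^1$.
Moreover $g^*X_\sigma=b_1y_1+b_2y_2$, where $y_1,y_2$ are the two special points
on the spine. Let $l$ be the number of points of $\partial X_\rho$ other than
$X_\sigma$. They all lie on bad divisors. By \eqref{eq:balance} and adjunction,
$\sum a_i=l-1$, the sum being over these $l$ points. This is impossible if the
$a_i$ are integers.

Choose $j>0$ with all $ja_i\in\ZZ$. There is a rational $j$-canonical form
$\eta$ on $X_\rho$ of order $-j$ at $X_\sigma$, of order $j(a_i-1)$ at the bad
points, and of order zero elsewhere. At a special point $E$ above a bad point,
$g^*\eta$ has order $j(a(\bu(E))-1)$, which is non-negative by
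\eqref{eq:integral}. So $g^*\eta$ is a constant multiple of $(dy/y)^j$, for a
coordinate $y$ with divisor $y_1-y_2$. Comparing leading coefficients at $y_1$
and $y_2$ gives $b_1^j=\pm b_2^j$, so $b_1=b_2$. Thus the absolute value of the
slope of $\delta\circ h$ is constant along the spine, and $\delta(u_\tau)=1$.
\end{proof}

\begin{example}\label{ex:klein}
Let $U$ be the quotient of $\GG_m^2$ by the free involution
$(\xi,\eta)\mapsto(\xi^{-1},-\eta)$. The quotient of $\PP^1\times\PP^1$, with
the image of the toric boundary, is a dlt log Calabi-Yau minimal model with a
zero-dimensional stratum. It has index two; see \cite{FMM} for such pairs in
general. It has four $A_1$ points on its one-dimensional strata, so
\cite[Prop.~1.6]{Walls} does not apply.

No compactification of $U$ satisfies Assumption~T. Indeed, by
\cite[Prop.~1.3]{Walls} its boundary would contain a cycle of rational curves.
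As $U$ is rational, this would give a non-zero logarithmic $2$-form on $U$. But
$d\log\xi\wedge d\log\eta$ is anti-invariant.

Let $X$ be the minimal resolution, with exceptional curves $E_1,\dots,E_4$, and
let $D=X\setminus U$. Write $D_0,D_\infty,D_1$ for the curves given by $\eta=0$,
by $\eta=\infty$ and by $\xi\in\{0,\infty\}$. Then
$K_X+D\equiv\frac12\sum E_i$. The skeleton is a half-plane bounded by the rays
through $e_0$ and $e_\infty$, and these rays are reflectors. Take numerical
curve classes. The function $\eta^2$ defines a ruling with fibre class
\[
F=2D_0+E_1+E_2=2D_\infty+E_3+E_4,\qquad\bar F=2e_1 .
\]
A class $A$ with $\bar A$ tangent to a cone of $\scrP$ is orthogonal to all
fibre components, so it is a multiple of $F$. Hence there are no non-trivial
walls. By Proposition~\ref{prop:maximal}, each reflector has $Y=Z+ct^FZ^{-1}$
with $Z=z^{e_1}$ and $c\in\QQ$. The broken lines for $e_1$ stay parallel to
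$e_1$, so $\vartheta_{e_1}(x)=Y$ in the adjacent cone.

Theorem~C now gives $2c=N^F_{e_1e_10}$. The fibre through a general point is
unobstructed and meets $D_1$ transversally in two points. These can be marked in
two ways. Hence $c=1$, and
\[
Y=Z+t^FZ^{-1}.
\]
By uniqueness, no consistent wall structure with trivial reflectors gives the
structure constants of this pair.
\end{example}

\begin{example}
Let $D$ be smooth and connected with $\pm(K_X+D)$ nef. Then $B$ is a ray, and
$\scrS_\can$ is a single reflector at the origin:
\[
Y=Z+\sum_{b,A}b\,N_{1,b}(A)\,t^AZ^{-b},\qquad\vartheta_p(x)=\Phi_p(Y).
\]
Here $A\cdot(K_X+D)=0$, and $N_{1,b}(A)$ counts rational curves of class $A$
with two contact points of orders $1$ and $b$, the second at a fixed point of
$D$. For $K_X+D=0$, compare \cite{Graefnitz,Wang,You1}.

Next let $X\to S$ be a Tyurin degeneration of Calabi-Yau manifolds, with special
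fibre $D=D_1+D_2$. Then $B$ is a quadrant. Every $\bar A$ is a multiple of
$e_1-e_2$, so there are no non-trivial walls. Broken lines bounce between the
two boundary rays. By Theorem~\ref{thm:patching}, $\Proj R$ is glued from two
affine lines. Their coordinates are $z^{-e_i}Y_i$, where $Y_i$ is the function
of the ray through $e_i$.
\end{example}

\appendix
\section{Gluing at a contracted component}

The gluing strata that occur in this paper need not be toric, so we cannot quote
Wu's formula as is done in \cite[\S4.2]{Walls}. We only glue at a contracted
component, however, and there a direct count is possible. The following lemma is
essentially contained in \cite{Gluing}.

\begin{lemma}\label{lem:logpoints}
Let $W_1\to W_0\leftarrow W_2$ be morphisms of fs log points over an
algebraically closed field $\kappa\supset\kk$, with monoids $Q_i$ and dual cones
$\omega_i$. Assume that some interior points of $\omega_1$ and $\omega_2$ have
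the same image in $\omega_0$. Let
$\Psi:\Lambda_{\omega_1}\oplus\Lambda_{\omega_2}\to\Lambda_{\omega_0}$ be the
difference map. After splitting the log structures, the morphisms are given by
maps $Q_0\to Q_i$ and elements $g_i\in\Lambda_{\omega_0}\otimes\kappa^\times$.

Then the fs fibre product is non-empty if and only if $g_1/g_2$ lies in the
image of $\Psi\otimes\kappa^\times$. In that case it has
$|\coker(\Psi)_\tors|$ points.
\end{lemma}

\begin{proof}
Take a point of the fibre product and split its log structure. Its two
projections give elements of $\Lambda_{\omega_i}\otimes\kappa^\times$ that
exhibit $g_1/g_2$ in the image. Conversely, if $g_1/g_2$ lies in the image, we
can change the splittings so that $g_1=g_2=1$. The fibre product is then
$\Spec\kappa[P]/\mathfrak a$. Here $P$ is the fs push-out, and $\mathfrak a$ is
generated by the non-zero elements of $Q_1$ and $Q_2$.

The given interior points define a linear function on $P$ that is positive on
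these elements. Every non-torsion element of $P$ has a multiple that is a
non-empty sum of them. So the reduced fibre product is
$\Spec\kappa[P^\gp_\tors]$. Finally $P^\gp$ is the cokernel of the transpose of
$\Psi$, whose torsion has the same order as that of $\coker\Psi$.
\end{proof}

Let $\tau_0$ be a type with one vertex, of class zero and cone $\sigma$, and
with $\ell\ge3$ legs of cone $\sigma$. Let $\scrM_0$ be the fibre of
$\scrM(X,\tau_0)$ over $\zeta\in X_\sigma^\circ$. Its maps are constant, so
$R\pi_*f^*\Theta_X(-x_\out)=0$. Hence $\scrM_0$ is \'etale over
$\foM(\tau_0)_\zeta$, and in particular reduced.

On a log curve of genus zero, a section of $\mathcal M_C^\gp$ with prescribed
contact orders of sum zero exists, and is unique up to $\mathcal M_W^\gp$. So a
constant stable map has exactly one basic enhancement, and it has no
automorphisms; compare \cite[\S4.2]{Walls}. The forgetful morphism to
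$\overline M_{0,\ell}$ is therefore finite and bijective. Its source is reduced
and its target is normal, so
\begin{equation}\label{eq:constant}
\scrM_0\cong\overline M_{0,\ell}.
\end{equation}

\begin{proposition}\label{prop:gluing}
Let $\tau$ be a type in which $v_\out$ has class zero and cone $\sigma$. Suppose
that $v_\out$ carries two legs $L_\out$, $L$ and $l\ge1$ edges, all with cone
$\sigma$. Let $\tau_1,\dots,\tau_l$ be its branches.
\begin{enumerate}
\item If $l=1$ and $\tau_1$ is a broken line type, then $N_\tau=N_{\tau_1}$.
\item Let $\delta:\Lambda_\sigma\to\ZZ$ be linear with $\delta(\bu(L))=1$.
Suppose that all $\tau_j$ are wall types with $h(\tau_{j,\out})\subset\ker
\delta_\RR$. Then $\tau$ has dimension $d-1$, and
\[
k_\tau\widetilde N_\tau=\prod_jk_{\tau_j}\widetilde N_{\tau_j}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1.} \emph{Reduction to a degree.}
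Split $\tau$ at the $l$ edges, and let $\tau_0$ be the piece containing
$v_\out$. We use \cite[Thms.~C, D]{ACGS}, with evaluation at the split nodes and
at $x_\out$. These theorems say that
\[
\foM^\ev(\cX,\tau)\longrightarrow\prod_{j=0}^l\foM^\ev(\cX,\tau_j)
\]
is finite and representable, and that $\scrM(X,\tau)$, with its obstruction
theory, is the pull-back of $\prod_j\scrM(X,\tau_j)$. They also describe this
morphism up to nilpotents. After adding the log structures at the split points,
it is the fs base change of the diagonal $X^l\to(X\times X)^l$.

We restrict to $\zeta$ and perform the virtual pull-back for $\tau_0$ first.
Constant maps are unobstructed, so the result is the fundamental class of
\[
\foY=\foM(\tau)_\zeta\times_{\foM(\tau_0)_\zeta}\scrM_0 .
\]
This stack is \'etale over $\foM(\tau)_\zeta$, and finite over
$\scrM_0\times\prod_{j\ge1}\foM(\tau_j)_\zeta$. By \eqref{eq:constant} we obtain
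a projective morphism
\[
c:\foY\longrightarrow\prod_{j\ge1}\foM(\tau_j)_\zeta .
\]

Put $\Lambda_j=h_*\Lambda_{\tau_{j,\out}}\subset\Lambda_\sigma$. The position of
$v_\out$ identifies $\Lambda_\tau$ with $\bigcap\Lambda_j$, which has rank $d$
in (1) and $d-1$ in (2). So source and target of $c$ are reduced of dimension
zero. Suppose that all geometric generic fibres of $c$ have the same number
$\deg c$ of points. Then \cite[Thm.~4.1]{Man} gives
\[
\widetilde N_\tau=\deg c\cdot\prod_j\widetilde N_{\tau_j}.
\]

\smallskip
{\bf Step 2.} \emph{Counting the fibre.}
Fix a geometric generic point $(\xi_1,\dots,\xi_l)$ of the target, over a field
$\kappa$. By dimension, its fibre consists of maps of type exactly $\tau$. So
the central curve is a point $\xi_0=(\PP^1;x_L,x_\out,y_1,\dots,y_l)$ of
$M_{0,l+2}$.

For given $\xi_0$, the gluings are counted by Lemma~\ref{lem:logpoints}. We take
$W_0=\zeta^l$, $W_1=\xi_0$ and $W_2=\prod_{j\ge1}\xi_j$, with the enlarged log
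structures. The hypothesis on interior points holds since $\tau$ is realizable.
The lattice of $W_1$ is $\Lambda_\sigma\oplus\ZZ^l$, and it maps to
$\Lambda_\sigma^l$ by $(m,\lambda)\mapsto(m-\lambda_ju_{\tau_j})_j$. As
$u_{\tau_j}\in\Lambda_j$, we find
\[
\coker\Psi=\coker\Bigl(\Lambda_\sigma\to\bigoplus_j\Lambda_\sigma/\Lambda_j
\Bigr).
\]
In case (1) this group is zero and $M_{0,3}$ is a point. So $\deg c=1$. Since
$\Aut(\tau)=\Aut(\tau_1)$, this proves (1).

In case (2) put $\Lambda_0=\ker\delta$. Then $k_{\tau_j}=[\Lambda_0:\Lambda_j]$.
Also $k_\tau=[\Lambda_0:\bigcap\Lambda_j]$, because $\delta(u_\tau)=-1$. Writing
$\Lambda_\sigma=\Lambda_0\oplus\ZZ$, we get
\[
|\coker(\Psi)_\tors|=k_\tau^{-1}\prod_jk_{\tau_j}.
\]
It remains to show that exactly one $\xi_0$ admits a gluing.

The image of $\Psi\otimes\kappa^\times$ consists of the tuples in
$(\Lambda_\sigma\otimes\kappa^\times)^l$ on whose entries $\delta$ takes a
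single value. Lift $\delta$ to $\mathcal M^\gp_\zeta$. Its pull-back to $\xi_j$
is a unit $c_j\in\kappa^\times$, since $\delta$ vanishes on $\Lambda_j$. The
torus $\Lambda_\sigma\otimes\GG_m$ acts on $\foM(\tau_j)_\zeta$ and rescales
$c_j$ by the character $\delta$. So the $c_j$ are pairwise distinct at a generic
point.

Up to a factor from the base, the pull-back of $\delta$ to the central curve is
a rational function $\varphi$ with divisor $x_L-x_\out$. A gluing therefore
exists exactly when $\varphi(y_j)/c_j$ is independent of $j$. Since $\varphi$ is
a coordinate on $\PP^1$ and the $c_j$ are distinct, this condition defines
exactly one point of $M_{0,l+2}$.
\end{proof}

\begin{thebibliography}{ACGS}

\bibitem[ACGS]{ACGS} D.~Abramovich, Q.~Chen, M.~Gross, B.~Siebert,
\emph{Punctured logarithmic maps}, Mem. Eur. Math. Soc. \textbf{15} (2025);
arXiv:2009.07720.

\bibitem[FMM]{FMM} S.~Filipazzi, M.~Mauri, J.~Moraga, \emph{Index of
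coregularity zero log Calabi-Yau pairs}, arXiv:2209.02925.

\bibitem[Gra]{Graefnitz} T.~Gr\"afnitz, \emph{Theta functions, broken lines and
2-marked log Gromov-Witten invariants}, arXiv:2204.12257.

\bibitem[Gro]{Gluing} M.~Gross, \emph{Remarks on gluing punctured logarithmic
maps}, arXiv:2306.02661.

\bibitem[GHS]{Theta} M.~Gross, P.~Hacking, B.~Siebert, \emph{Theta functions on
varieties with effective anti-canonical class}, Mem. Amer. Math. Soc.
\textbf{278} (2022).

\bibitem[GS1]{Assoc} M.~Gross, B.~Siebert, \emph{Intrinsic mirror symmetry},
arXiv:1909.07649.

\bibitem[GS2]{Walls} M.~Gross, B.~Siebert, \emph{The canonical wall structure
and intrinsic mirror symmetry}, Invent. Math. \textbf{229} (2022);
arXiv:2105.02502.

\bibitem[J]{Johnston} S.~Johnston, \emph{Punctured log Gromov-Witten theory of
log modifications and double ramification cycles with target log variety},
arXiv:2609.16602.

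\bibitem[KWY]{KWY} S.~Keel, L.~White, T.~Y.~Yu, \emph{Log Calabi-Yau mirror
symmetry and non-archimedean disks}, arXiv:2411.04067.

\bibitem[KY]{KY} S.~Keel, T.~Y.~Yu, \emph{The Frobenius structure theorem for
affine log Calabi-Yau varieties containing a torus}, Ann. of Math.
\textbf{198} (2023).

\bibitem[M]{Man} C.~Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom.
\textbf{21} (2012).

\bibitem[O]{OAI} OpenAI, \emph{Log abundance in characteristic zero}, preprint,
September 2026.

\bibitem[W]{Wang} Y.~Wang, \emph{Gross-Siebert intrinsic mirror ring for smooth
log Calabi-Yau pairs}, arXiv:2209.15365.

\bibitem[Y1]{You1} F.~You, \emph{The proper Landau-Ginzburg potential, intrinsic
mirror symmetry and the relative mirror map}, arXiv:2209.15371.

\bibitem[Y2]{You2} F.~You, \emph{Orbifold theta functions and mid-age
invariants}, arXiv:2403.17077.

\end{thebibliography}

\end{document}
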